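\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\U}{\mathcal U}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\renewcommand{\Re}{\operatorname{Re}}

\title[Riesz transforms with drift]{Endpoint inequalities for Riesz transforms with drift on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Riesz transforms of a sublaplacian with drift near $L^1$. On every connected Lie group, we show that those of order two are of weak type $(1,1)$, which settles the case left open by Li and Sj\"ogren on the Heisenberg groups. Those of order $k\ge3$ are of weak type $L\log^{k/2-1}L$, and this exponent is optimal. On simply connected nilpotent groups we determine the exact exponent of each individual transform, in terms of a filtration of the enveloping algebra in which the drift has weight two. We also find the resulting growth of $L^p$ norms as $p\downarrow1$, and make the criterion explicit on H-type groups.
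\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two abelian examples}

The classical Riesz transforms are of weak type $(1,1)$ whatever their order. If a drift is added to the Laplacian, the natural measure grows exponentially, and only some of the Riesz transforms keep this property. Our goal is to find out which ones. Two examples will show what to expect.

\begin{example}\label{ex-line}
On $\R$, the operator $L=-\partial_x^2-\partial_x$ is symmetric with respect to $d\mu=e^x\,dx$. It describes a particle which diffuses while moving to the right at unit speed. Let $q_t$ be the Gaussian density with mean $t$ and variance $2t$. Then
\[
L^{-\alpha}f=e^{-x}\big((e^xf)*k_\alpha\big),\qquad
k_\alpha=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}q_t\,dt .
\]
One finds $k_1=\min(1,e^x)$, so $|L^{-1}f|\le e^{-x}\|f\|_{L^1(\mu)}$. Since $\mu\{e^{-x}>\lambda\}=1/\lambda$, the operator $L^{-1}$ is of weak type $(1,1)$. For general $\alpha$ and a bump function $f$, the function $L^{-\alpha}f$ behaves like $x^{\alpha-1}e^{-x}$ at $+\infty$. This is not in weak $L^1(\mu)$ if $\alpha>1$. Differentiation does not help, because it reproduces $e^{-x}$. Thus $\partial_x^kL^{-k/2}$ is not of weak type $(1,1)$ for $k\ge3$.
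\end{example}

\begin{example}\label{ex-Rm}
On $\R^m$, take $L=-\Delta-\partial_1$ and $d\mu=e^{x_1}dx$. When the particle has travelled a distance $t$, it has spread by about $t^{1/2}$ in the other directions. So each transverse derivative of the kernel gains a factor $x_1^{-1/2}$. Let $D$ be a constant coefficient operator, homogeneous of degree $k$, whose order in $\partial_1$ is $q$. Li and Sj\"ogren \cite{LS21} proved that $DL^{-k/2}$ is of weak type $(1,1)$ if and only if $q\le2$. For $q\ge3$ the space $L^1$ must be replaced by $L\log^{q/2-1}L$.
\end{example}

\subsection{A nonabelian example: the Heisenberg group}

\begin{example}\label{ex-heis}
On the Heisenberg group $\mathbb H_1=\R^3$, let
\[
X=\partial_x-\tfrac12y\,\partial_z,\qquad Y=\partial_y+\tfrac12x\,\partial_z,\qquad Z=[X,Y]=\partial_z ,
\]
and take $L=-X^2-Y^2-X$ and $d\mu=e^x\,dx\,dy\,dz$. Li and Sj\"ogren \cite{LS22} proved, for Heisenberg groups of all dimensions, that the Riesz transforms of order one are of weak type $(1,1)$, and that in each order $k\ge3$ some transform is not. Order two was left open.

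We shall see that weak type $(1,1)$ does hold in order two, and that the rule in higher orders differs from the Euclidean one. The coordinate $z$ measures the area swept out by the particle. At time $t$ we have $x\approx t$ and $|y|\approx t^{1/2}$, so $|z|\approx t^{3/2}$. Hence $Z$, which has order two, gains as much decay as three transverse derivatives. For instance, $XYX^3L^{-5/2}$ and $YX^4L^{-5/2}$ each require $L\log L$, whereas their difference $ZX^3L^{-5/2}$ is of weak type $(1,1)$.
\end{example}

\subsection{Sublaplacians with drift}

Let $G$ be a connected Lie group with identity $e$ and right Haar measure $dx$. Let $X_1,\dots,X_m$ be linearly independent left-invariant vector fields which generate its Lie algebra $\g$. Fix a nonzero continuous homomorphism $h:G\to\R$, and set $\chi=e^h$ and $d\mu=\chi\,dx$. The \textbf{sublaplacian with drift} is $L=-\sum_j(X_j^2+(X_jh)X_j)$. An orthogonal change of the $X_j$ does not affect $L$, and a common rescaling multiplies $L$ by a constant. So we may assume that
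\begin{equation}\label{normal}
X_1h=1,\qquad X_jh=0\quad(j\ge2),\qquad L=-\sum_{j=1}^mX_j^2-X_1 .
\end{equation}
The operator $L$ is essentially self-adjoint on $C_c^\infty(G)\subset L^2(\mu)$; see \cite{HMM}. Since $\chi^{1/2}L\chi^{-1/2}=-\sum X_j^2+\frac14$, we have $L\ge\frac14$.

Let $\U$ be the algebra of left-invariant differential operators. It is spanned by the \textbf{words} $X_J=X_{j_1}\cdots X_{j_k}$, where $|J|=k\ge0$. We say that $D\in\U$ has \textbf{order} at most $k$ if it is a combination of words of length at most $k$.

\begin{notation}
Throughout, $\alpha>0$, the operator $D\in\U$ is nonzero and has order at most $2\alpha$, and
\[
T=DL^{-\alpha}.
\]
The \textbf{Riesz transforms of order $k$} are the linear combinations of the operators $X_JL^{-k/2}$ with $|J|=k$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$. Positive constants $c,C$ may depend on $G$, the $X_j$, $h$, $D$ and $\alpha$, and $a\asymp b$ means $cb\le a\le Cb$.
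\end{notation}

\begin{definition}
Let $\beta\ge0$. A bounded operator $S$ on $L^2(\mu)$ is of \textbf{weak type $L\log^\beta L$} if
\[
\mu\{|Sf|>\lambda\}\le C\int_G\frac{|f|}\lambda\log^\beta\Big(e+\frac{|f|}\lambda\Big)\,d\mu
\qquad\text{for all } f\in L^2(\mu),\ \lambda>0.
\]
For $\beta=0$ this is weak type $(1,1)$.
\end{definition}

\begin{definition}
Give the letter $X_1$ weight $2$ and the letters $X_2,\dots,X_m$ weight $1$. The weight of a word, or of an iterated bracket, is the sum of the weights of its letters. Let $\U_w$ be the span of the words of weight at least $w$. Let $D^\sharp=\chi D\chi^{-1}$, which is obtained from $D$ by substituting $X_1-1$ for $X_1$. The \textbf{drift weight} of $D$ is
\[
w(D)=\sup\{w: D^\sharp\in\U_w\}.
\]
\end{definition}

Thus $w(D)=0$ exactly when $D^\sharp$ has a nonzero constant term, that is, when $D(\chi^{-1})\ne0$. On a nilpotent group $w(D)$ is finite, and Lemma \ref{pbw} shows how to compute it.

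\subsection{Statement of results}

\begin{theorem}\label{thm-general}
On every connected Lie group, $T$ is of weak type $L\log^\beta L$ with $\beta=\max(0,\alpha-1)$. If $w(D)=0$, no smaller $\beta\ge0$ will do.
\end{theorem}

Since $w(X_1^k)=0$, we obtain the following.

\begin{corollary}\label{cor-two}
On every connected Lie group, the Riesz transforms with drift of order $k$ are all of weak type $(1,1)$ if and only if $k\le2$. In particular, the second-order Riesz transforms with drift on the Heisenberg groups are of weak type $(1,1)$.
\end{corollary}

Our main theorem gives the exact answer for every $D$ on a nilpotent group. The step is arbitrary, and no stratification or homogeneity is assumed.

\begin{theorem}\label{thm-main}
Let $G$ be nilpotent and simply connected, and let $\beta\ge0$. Then $T$ is of weak type $L\log^\beta L$ if and only if
\[
\beta\ge\alpha-1-\tfrac12w(D).
\]
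In particular, $T$ is of weak type $(1,1)$ if and only if $w(D)\ge2\alpha-2$.
\end{theorem}

Section \ref{sec-general} proves the upper bound in Theorem \ref{thm-general}, by comparing the large-time part of $T$ with $L^{-1}$. This comparison does not see the decay gained from $D$, so Theorem \ref{thm-main} needs a different argument. Section \ref{sec-nil} describes the geometry associated with the weights. In Section \ref{sec-kernel} we estimate the kernel of $T$ by a contour integral, and in Section \ref{sec-partitions} we show that the resulting majorant is of weak type. The lower bounds are proved in Section \ref{sec-optimal}, and Section \ref{sec-conseq} contains applications.

\subsection{Previous work}

Lohou\'e and Mustapha \cite{LM} proved $L^p$ bounds, $1<p<\infty$, for Riesz transforms with drift on amenable groups. The general setting used here is that of Hebisch, Mauceri and Meda \cite{HMM}, and we rely on the local theory of Bruno, Peloso, Tabacco and Vallarino \cite{BPTV}.

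The endpoint problem on $\R^m$ was solved by Li, Sj\"ogren and Wu \cite{LSW} in order one, and by Li and Sj\"ogren \cite{LS21} in all orders. Theorem \ref{thm-main} contains these results, and the form of the Orlicz inequality is taken from \cite{LS21}. Li and Sj\"ogren also treated orders one and two on real hyperbolic spaces \cite{LS17}. Their paper \cite{LS22}, described in Example \ref{ex-heis}, is the closest to ours. The second-order problem on the Heisenberg groups is still recorded as open in the 2026 paper of Garg and Garg \cite{GG}. The same threshold of order two occurs for Gaussian measures; see \cite{CCS} and its references.

Recently Ouyang, Spector and Stockdale \cite{OSS} obtained a dimension-free weak type bound for the classical first-order Riesz transform from an obstacle problem, and Mukherjee \cite{Mu} extended it to $\R^m$ with drift. Our concern is with orders two and higher, and we do not track the dependence of constants on the group.

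Several of our tools come from other subjects. The filtration of $\g$ in which the drift has weight two is, up to the position of the drift itself, the one used in limit theorems for noncentered random walks by Cr\'epel and Raugi \cite{CR} and B\'enard and Breuillard \cite{BB}. Lifting to a free nilpotent group is due to Rothschild and Stein \cite{RS}, and was applied at large scales in \cite{NRS}. The random partitions of Section \ref{sec-partitions} are a variant of those of Calinescu, Karloff and Rabani \cite{CKR}. Naor and Tao \cite{NT} used such partitions to reduce maximal inequalities to martingale inequalities.

\section{General Lie groups}\label{sec-general}

\subsection{The heat kernel $p_t$}

Let $d$ be the Carnot--Carath\'eodory distance of the $X_j$, with balls $B(x,r)$, and write $|x|=d(e,x)$. There is a positive character $\theta$ such that $\mu(yE)=\theta(y)\mu(E)$ for all Borel sets $E$. Every positive character is bounded by $e^{C|x|}$.

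We quote the following facts from \cite[Section 2, Lemma 2.3 and Theorem 3.2]{BPTV}. The semigroup $e^{-tL}$ has a smooth, positive, symmetric kernel $p_t(x,y)$ with respect to $\mu$, whose integral in either variable is $1$. With $p_t(x)=p_t(x,e)$ we have $p_t(x,y)=\theta(y)^{-1}p_t(y^{-1}x)$. There is an integer $d_0$ such that
\begin{equation}\label{volume}
\mu(B(e,r))\asymp r^{d_0}\quad(r\le1),\qquad \mu(B(e,r))\le Ce^{Cr}\quad(r\ge1).
\end{equation}
For every word $X_J$,
\begin{equation}\label{gauss}
|X_Jp_t(x)|\le C\chi(x)^{-1/2}\,t^{-(d_0+|J|)/2}e^{Ct}e^{-c|x|^2/t}\qquad(t>0,\ x\in G).
\end{equation}
Finally, $X_J(L+b)^{-|J|/2}$ is bounded on $L^2(\mu)$ when $b$ is large enough.

Since $L\ge\frac14$, the spectral theorem now shows that $T$ is bounded on $L^2(\mu)$ and that
\begin{equation}\label{L2decay}
\|De^{-tL}\|_{2\to2}\le Ce^{-t/4}\qquad(t\ge1).
\end{equation}

\begin{lemma}\label{harnack}
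For each $A\in\U$ there is $C$ such that $|Ap_t(x)|\le Cp_{t+1}(x)$ for all $t\ge1$ and $x\in G$. Moreover, $Ap_t=O(e^{-t/4})$ as $t\to\infty$, locally uniformly on $G$.
\end{lemma}

\begin{proof}
The local Harnack inequality \cite[Theorem III.2.1]{VSC} states that, for each fixed differential operator $A'$, positive solutions of $\partial_su=\sum X_j^2u$ on $(0,\infty)\times G$ satisfy $|A'u(1,e)|\le Cu(2,e)$. Apply it to
\[
u(s,y)=e^{s/4}\chi(y)^{1/2}p_{t-1+s}(xy),
\]
with $A'u=A(\chi^{-1/2}u)$. This gives the first assertion. The second follows from it, because the semigroup property and the Cauchy--Schwarz inequality give $p_t(x)\le e^{-(t-1)/4}p_1(e,e)^{1/2}p_1(x,x)^{1/2}$ for $t\ge1$.
\end{proof}

We split $T=T_0+T_\infty$, where
\[
T_0=\frac1{\Gamma(\alpha)}D\int_0^1t^{\alpha-1}e^{-tL}\,dt,\qquad
T_\infty=\frac1{\Gamma(\alpha)}\int_1^\infty t^{\alpha-1}De^{-tL}\,dt .
\]

\subsection{Small times}

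The operator $T_0$ is handled by standard singular integral theory.

\begin{proposition}\label{local}
$T_0$ is of weak type $(1,1)$.
\end{proposition}

\begin{proof}
The operator $T_0$ is the product of $T$ and a bounded function of $L$, so it is bounded on $L^2(\mu)$. Off the diagonal its kernel is $k_0(x,y)=\Gamma(\alpha)^{-1}\int_0^1t^{\alpha-1}D_xp_t(x,y)\,dt$. For $t\le1$ we have
\[
\int|D_xp_t(x,y)|e^{d(x,y)/\sqrt t}\,d\mu(x)\le Ct^{-\alpha},\qquad
\int|X_{j,y}\,p_t(x,y)|e^{d(x,y)/\sqrt t}\,d\mu(x)\le Ct^{-1/2}.
\]
Indeed, by left invariance we may take $y=e$. The two derivatives are then $Dp_t(x)$ and $\theta(x)^{-1}(X_jp_t)(x^{-1})$, so \eqref{volume} and \eqref{gauss} apply. Writing $p_t(x,y)=\int p_{t/2}(x,z)p_{t/2}(z,y)\,d\mu(z)$, we combine the two bounds to get
\[
\int|X_{j,y}D_xp_t(x,y)|e^{d(x,y)/\sqrt t}\,d\mu(x)\le Ct^{-\alpha-1/2}.
\]
The first of these three bounds gives, for each $\epsilon>0$,
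\begin{equation}\label{k0tail}
\sup_y\int_{d(x,y)\ge\epsilon}|k_0(x,y)|\,d\mu(x)<\infty .
\end{equation}
Integrating the last one along a shortest horizontal path from $y$ to $y'$, of length $r$, gives H\"ormander's condition
\[
\int_{d(x,y)>2r}|k_0(x,y)-k_0(x,y')|\,d\mu(x)\le Cr\int_0^1t^{-3/2}e^{-r/\sqrt t}\,dt\le C .
\]

Suppose $f$ is supported in $B(x_0,1)$. Then
\[
\mu\{x\in B(x_0,2):|T_0f(x)|>\lambda\}\le C\|f\|_1/\lambda .
\]
This is trivial if $\lambda\mu(B(x_0,2))\le C\|f\|_1$. For larger $\lambda$, the Calder\'on--Zygmund decomposition involves only balls of bounded radius, on which $\mu$ is doubling, and the usual argument \cite[Chapter III]{CW} applies.

For general $f$, choose a maximal $1$-separated set $\{x_i\}$, and write $f=\sum f_i$ with disjointly supported $f_i$ vanishing outside $B(x_i,1)$. The balls $B(x_i,2)$ have bounded overlap, so $\sum 1_{B(x_i,2)}T_0f_i$ obeys the weak type bound. The remaining part of $T_0f$ has $L^1$ norm at most $C\|f\|_1$, by \eqref{k0tail}.
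\end{proof}

\subsection{Large times}

We begin with a classical truncation argument. For measurable $f\ge0$ we interpret $L^{-1}f$ as $\int_0^\infty e^{-tL}f\,dt$.

\begin{lemma}\label{green}
For $f\ge0$ and $\lambda>0$, we have $\mu\{L^{-1}f>\lambda\}\le4\|f\|_1/\lambda$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume $f\in L^1\cap L^2$. Let $u=L^{-1}f\ge0$ and $v=\min(u,\lambda)$. Then $v$ is in the form domain of $L$, and $X_jv=1_{\{u<\lambda\}}X_ju$. Hence
\[
\tfrac14\lambda^2\mu\{u>\lambda\}\le\tfrac14\|v\|_2^2\le\sum_j\|X_jv\|_2^2
=\sum_j\int X_ju\,X_jv\,d\mu=\int fv\,d\mu\le\lambda\|f\|_1 .\qedhere
\]
\end{proof}

The next lemma turns growth of a kernel into a power of the logarithm. It will be used again in Section \ref{sec-partitions}.

\begin{lemma}\label{splitting}
Let $S$ be a bounded operator on $L^2(\mu)$, let $\beta\ge0$, and let $W$ be an integral operator with nonnegative kernel which is of weak type $(1,1)$. Suppose that for all $\tau\ge1$ and $f\in L^2(\mu)$,
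\[
|Sf|\le C\tau^\beta W|f|+R_\tau f,\qquad\text{where }\ \|R_\tau f\|_2\le Ce^{-\tau/8}\|f\|_2 .
\]
Then $S$ is of weak type $L\log^\beta L$.
\end{lemma}

\begin{proof}
By homogeneity we may take $\lambda=1$. Write $f=\sum_{j\ge0}f_j$, where $f_0=f1_{\{|f|\le1\}}$ and $f_j=f1_{\{e^{j-1}<|f|\le e^j\}}$ for $j\ge1$. Apply the hypothesis to $f_j$ with $\tau_j=1+8j$, and sum. We get
\[
|Sf|\le CW\big(|f|\log^\beta(e+|f|)\big)+\sum_j|R_{\tau_j}f_j| .
\]
The weak type of $W$ takes care of the first term. Since $\|f_j\|_2^2\le e^j\|f\|_1$, the second term has $L^2$ norm at most $C\sum e^{-j/2}\|f\|_1^{1/2}$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm-general}]
Let $\beta=\max(0,\alpha-1)$. By Lemma \ref{harnack} and left invariance, $|De^{-tL}f|\le Ce^{-(t+1)L}|f|$ for $t\ge1$. Therefore
\[
|T_\infty f|\le C\tau^\beta L^{-1}|f|+C\int_\tau^\infty t^{\alpha-1}|De^{-tL}f|\,dt .
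\]
By \eqref{L2decay} and Lemma \ref{green}, Lemma \ref{splitting} applies to $T_\infty$. Proposition \ref{local} applies to $T_0$.
\end{proof}

\section{Nilpotent groups}\label{sec-nil}

In Sections \ref{sec-nil}--\ref{sec-partitions}, $G$ is nilpotent and simply connected.

\subsection{Weights and their elementary properties}

Let $\g_j$ be the span of the iterated brackets of $X_1,\dots,X_m$ of weight at least $j$, a single letter counting as a bracket. Then $\g_1=\g$, $[\g_i,\g_j]\subset\g_{i+j}$, and $\g_j=0$ for large $j$. Choose a basis $(E_i)$ of $\g$ and integers $w_i\ge1$ such that
\begin{equation}\label{adapted}
\g_j=\operatorname{span}\{E_i:w_i\ge j\}\qquad\text{for all } j.
\end{equation}
We can take each $E_i$ to be a bracket of weight $w_i$, since such brackets span $\g_{w_i}/\g_{w_i+1}$. Every bracket other than $X_1$ annihilates $h$. So we can also arrange that $E_1=X_1$, $w_1=2$, and $E_ih=0$ for $i\ge2$.

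\begin{notation}
We use coordinates $x=\exp\sum x_iE_i$. Then $x_1=h(x)$, $x^{-1}=-x$, and $dx$ is Lebesgue measure. Put
\[
\delta_Rx=(R^{w_i}x_i),\qquad \|x\|=\max_i|x_i|^{1/w_i},\qquad B_R=\{\|x\|\le R\},\qquad Q=\sum_iw_i .
\]
The maps $\delta_R$ need not be automorphisms. For a multi-index $\gamma$, let $[\gamma]=\sum\gamma_iw_i$. The \textbf{degree} of a polynomial always means its weighted degree, so that $x^\gamma$ has degree $[\gamma]$.
\end{notation}

A bracket of $E_{i_1},\dots,E_{i_l}$ can have a nonzero $E_i$ component only if $w_i\ge w_{i_1}+\dots+w_{i_l}$. By the Baker--Campbell--Hausdorff formula, the $i$th coordinate of a product is therefore a polynomial of degree at most $w_i$ in the coordinates of the factors. Differentiating, we see that the coefficient of $\partial_i$ in the vector field $E_j$ has degree at most $w_i-w_j$. Hence every $A\in\U_w$ has the form
\begin{equation}\label{diffop}
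A=\sum_\gamma a_\gamma(x)\partial^\gamma,\qquad \deg a_\gamma\le[\gamma]-w,
\end{equation}
where a polynomial of negative degree is zero.

\begin{lemma}\label{boxes}
There is $C_0\ge1$ such that
\[
xyx^{-1}v\in B_{R+C_0r}\qquad\text{whenever } 1\le r\le R,\quad x,v\in B_R,\quad y\in B_r .
\]
In particular, $B_rB_R$ and $B_RB_r$ are contained in $B_{R+C_0r}$.
\end{lemma}

\begin{proof}
The polynomial $(xyx^{-1}v)_i-v_i$ has degree at most $w_i$ and vanishes at $y=e$. So each of its monomials contains a coordinate of $y$, and is $O(rR^{w_i-1})$. Thus $|(xyx^{-1}v)_i|\le R^{w_i}+C_0rR^{w_i-1}\le(R+C_0r)^{w_i}$. For the last assertion, take $x=e$, and then take inverses.
\end{proof}

\begin{lemma}\label{pbw}
For any ordered basis satisfying \eqref{adapted}, the ordered monomials $E^\gamma$ with $[\gamma]\ge w$ form a basis of $\U_w$. Moreover, if $A\in\U_w\setminus\U_{w+1}$, there is a polynomial $P$ of degree at most $w$ such that $AP\equiv1$.
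\end{lemma}

\begin{proof}
The ordered monomials are independent by the Poincar\'e--Birkhoff--Witt theorem, and $E^\gamma\in\U_{[\gamma]}$. Conversely, a word of weight at least $w$ is a combination of products of the $E_i$ of total weight at least $w$. Putting these in order never lowers the total weight, because $[E_i,E_j]\in\g_{w_i+w_j}$. This proves the first assertion.

It follows that $\U/\U_{w+1}$ has the same dimension as the space $\mathcal P_w$ of polynomials of degree at most $w$. By \eqref{diffop}, $\U_{w+1}$ annihilates $\mathcal P_w$, so $(A,P)\mapsto AP(e)$ is a pairing of these two spaces. If $AP(e)=0$ for all $A\in\U$, then all derivatives of $P$ vanish at $e$, and $P=0$. So the pairing is perfect. Given $A\in\U_w\setminus\U_{w+1}$, we can thus find $P\in\mathcal P_w$ with $AP(e)=1$. By \eqref{diffop}, $AP$ is constant.
\end{proof}

\subsection{Lifting}

Let $\tilde G$ be the simply connected free nilpotent group of the same step as $G$, with generators $Y_0,Y_1,\dots,Y_m$. For $r>0$, let $\pi_r:\tilde G\to G$ be the homomorphism determined by
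\[
Y_0\mapsto r^2X_1,\qquad Y_j\mapsto rX_j\quad(1\le j\le m).
\]
Thus $X_1$ is lifted twice, once as a drift and once as a direction of diffusion. In exponential coordinates $\pi_r$ is linear. It sends a bracket of the $Y_j$ to $r^l$ times a fixed element of $\g_l$, for some $l$. Hence the linear maps $M_r=\delta_r^{-1}\pi_r$ are uniformly bounded for $r\ge1$.

Given a word or a bracket in the $X_j$, we indicate with a tilde the result of replacing $X_1$ by $Y_0$, and $X_j$ by $Y_j$ for $j\ge2$. Then $M_r\tilde E_i=E_i$. Complete the $\tilde E_i$ to a basis, and let $\Omega$ be an open coordinate cube about the identity of $\tilde G$, so small that $M_r\Omega\subset B_1$ for all $r\ge1$. Integrating first in the $\tilde E_i$ directions, we find that for $r\ge1$ and $\varphi\ge0$,
\begin{equation}\label{push}
\pi_r\Omega\subset B_r,\qquad \int_\Omega\varphi(\pi_ry)\,dy\le Cr^{-Q}\int_{B_r}\varphi\,dx .
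\end{equation}

\begin{lemma}\label{interior}
For each $A\in\U_w$ there is a constant $C$ with the following property. Let $r\ge1$, $x\in G$, and $z\in\mathbb C$ with $|\Re\sqrt z|\le1/r$. If $u$ is a smooth solution of $(\sum X_j^2-X_1+z)u=0$ near $xB_r$, then
\[
|Au(x)|\le Cr^{-w-Q}\int_{xB_r}|u(y)|\,dy .
\]
\end{lemma}

\begin{proof}
On $\Omega'=\Omega\times(-1,1)$, the function $v(y,s)=u(x\,\pi_ry)e^{sr\sqrt z}$ satisfies
\[
\Big(\sum_{j=1}^mY_j^2+\partial_s^2-Y_0\Big)v=0 .
\]
This equation does not depend on $r$, $x$ or $z$. The fields $Y_0,\dots,Y_m,\partial_s$ are bracket generating, so all its distributional solutions are smooth by H\"ormander's theorem \cite{Ho}. The solutions in $L^1(\Omega')$ form a Banach space, and by the closed graph theorem its inclusion in $C^\infty(\Omega')$ is continuous. So for a word $X_J$ of weight $l\ge w$,
\[
r^l|X_Ju(x)|=|\tilde X_Jv(e,0)|\le C\|v\|_{L^1(\Omega')} .
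\]
The factor $e^{sr\sqrt z}$ is bounded, and the lemma follows from \eqref{push}.
\end{proof}

Let $\xi_t$ be the diffusion with generator $-L$, started at $e$. Its density with respect to $dx$ is
\[
q_t=\chi p_t ,
\]
and we have $\partial_tq_t=(\sum X_j^2-X_1)q_t$ and $D^\sharp q_t=\chi Dp_t$. By \eqref{normal}, $h(\xi_t)$ is Gaussian with mean $t$ and variance $2t$.

\begin{lemma}\label{moments}
For each $M>0$, we have $\Ex\|\xi_t\|^M\le C_M(1+t)^{M/2}$.
\end{lemma}

\begin{proof}
Let $\tilde\xi$ be the diffusion on $\tilde G$ with generator $\sum_{j\ge1}Y_j^2+Y_0$. Then $\pi_r\tilde\xi$ has generator $-r^2L$, so $\xi_t$ has the law of $\pi_{\sqrt t}\,\tilde\xi_1$. The coordinates of $\tilde\xi_1$ are finite combinations of iterated Stratonovich integrals, and hence have moments of all orders. Finally, $\|\pi_ry\|\le C(1+r)(1+\max_i|y_i|)$, because $M_r$ is bounded for $r\ge1$ and $\pi_r$ is bounded for $r\le1$.
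\end{proof}

\section{Moving the contour}\label{sec-kernel}

\begin{notation}
For a function $k$ on $G$, put
\[
S_kf=\chi^{-1}\big((\chi f)*k\big),\qquad\text{where }\ F*k(x)=\int F(y)k(y^{-1}x)\,dy .
\]
\end{notation}

Since $\chi^{1/2}S_kf=(\chi^{1/2}f)*(\chi^{-1/2}k)$, Young's inequality gives
\begin{equation}\label{young}
\|S_k\|_{1\to1}\le\int|k|\,dx,\qquad \|S_k\|_{2\to2}\le\int\chi^{-1/2}|k|\,dx .
\end{equation}
As $G$ is unimodular, we have $\theta=\chi$ and $De^{-tL}=S_{D^\sharp q_t}$. For $x\ne e$, define
\[
K(x)=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}D^\sharp q_t(x)\,dt .
\]
We estimate $K(x)$ by writing it as an integral of resolvent kernels. The spectral gap lets the contour pass to the right of the branch point $z=0$, and we let it do so at a distance of order $1/h(x)$. No formula for $q_t$ is needed.

\begin{theorem}\label{kernel}
Let $w=w(D)$ and $h_*=\max(1,h)$. There is $R_0\ge1$ such that for every $M>0$,
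\[
|K(x)|\le C_M\,h_*(x)^{\alpha-(w+Q)/2}\left(\frac{\sqrt{h_*(x)}}{\|x\|}\right)^M\qquad\text{for }\|x\|\ge R_0 .
\]
\end{theorem}

\begin{proof}
Let $\eta=1/(2+2C_0)$ and $R_0=4/\eta$. Fix $x$ with $\|x\|\ge R_0$, and set $r=\max(4,\eta\sqrt{h_*(x)})$. Then $r\asymp\sqrt{h_*(x)}$ and $r\le\eta\|x\|$. If $y\in xB_r$, then $x\in yB_r$, and Lemma \ref{boxes} gives $\|x\|\le\|y\|+(1+C_0)r$. Thus
\begin{equation}\label{onbox}
\|y\|\ge\tfrac12\|x\|\quad\text{and}\quad h(y)\le h(x)+r^2\le Cr^2\qquad\text{for } y\in xB_r .
\end{equation}

We first bound the probability of finding $\xi_t$ in this set. Take $s=8/r^2\le\frac12$. Then
\[
\Prob\{h(\xi_t)\le Cr^2\}\le e^{8C}\,\Ex e^{-sh(\xi_t)}=e^{8C}e^{-(s-s^2)t}\le e^{8C}e^{-4t/r^2}.
\]
By Lemma \ref{moments}, $\Prob\{\|\xi_t\|\ge\frac12\|x\|\}\le C_M(1+t)^M\|x\|^{-2M}$. We take the geometric mean of the two bounds, and use $1+t\le r^2(1+t/r^2)$, to obtain
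\begin{equation}\label{prob}
\int_{xB_r}q_t(y)\,dy\le C_M\Big(\frac r{\|x\|}\Big)^Me^{-3t/(2r^2)} .
\end{equation}

For $\Re z\le\frac1{16}$, let $u_z=\int_0^\infty e^{zt}q_t\,dt$. On compact subsets of $G\setminus\{e\}$, each spatial derivative of $q_t$ is $O(\min(t,e^{-t/4}))$, by \eqref{gauss} and Lemma \ref{harnack}. So $u_z$ is smooth off $e$, and integration by parts in $t$ gives $(\sum X_j^2-X_1+z)u_z=0$ there.

Let $\mathcal H$ be the contour which runs from $-\infty$ to $-r^{-2}$ along the lower side of the negative axis, goes counterclockwise around the circle $|z|=r^{-2}$, and returns along the upper side. On $\mathcal H$ we have $|\Re\sqrt z|\le1/r$ and $\frac32r^{-2}-\Re z\ge\frac12|z|$. By \eqref{onbox}, $e\notin xB_r$. Hence Lemma \ref{interior} and \eqref{prob} yield
\[
|D^\sharp u_z(x)|\le C_M\,r^{-w-Q}\Big(\frac r{\|x\|}\Big)^M\frac1{|z|}\qquad(z\in\mathcal H).
\]
Hankel's formula says that $t^{\alpha-1}/\Gamma(\alpha)=\frac1{2\pi i}\int_{\mathcal H}z^{-\alpha}e^{zt}\,dz$. Since $\int_{\mathcal H}|z^{-\alpha}e^{zt}|\,|dz|\le C_r(t^{-1}+e^{t/16})$, Fubini's theorem applies and gives
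\[
K(x)=\frac1{2\pi i}\int_{\mathcal H}z^{-\alpha}D^\sharp u_z(x)\,dz .
\]
As $\int_{\mathcal H}|z|^{-\alpha-1}|dz|=Cr^{2\alpha}$, we conclude that $|K(x)|\le C_Mr^{2\alpha-w-Q}(r/\|x\|)^M$.
\end{proof}

\section{Random partitions}\label{sec-partitions}

Theorem \ref{kernel} says that $K$ is concentrated where $\|x\|$ is comparable to $\sqrt{h(x)}$. This suggests the following model kernels. Let $\nu=Q-2$, and for $a\ge1$ put
\[
\Lambda_a(x)=
\begin{cases}
h(x)^{-\nu/2}&\text{if } h(x)\ge1\text{ and }\|x\|\le a\sqrt{h(x)},\\
0&\text{otherwise.}
\end{cases}
\]
The integral of $\Lambda_a$ over each slice $\{h=s\}$, $s\ge1$, is the same constant multiple of $a^\nu$. Thus $\Lambda_a$ is not integrable, and it plays the role of $k_1$ in Example \ref{ex-line}.

\begin{theorem}\label{cone}
There is a constant $C$ such that for all $a\ge1$, $f\ge0$ and $\lambda>0$,
\[
\mu\{S_{\Lambda_a}f>\lambda\}\le Ca^\nu\|f\|_1/\lambda .
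\]
\end{theorem}

The idea is to replace the averaging between two slices by a conditional expectation. The sum over earlier slices then satisfies a one-step recursion, to which the following lemma applies.

\begin{lemma}\label{telescope}
Let $F_j\ge0$, $j\ge j_0$, be integrable functions on a finite measure space, whose measure we denote by $|\cdot|$. Let each $\Pi_j$ be a conditional expectation or zero. Define $u_{j_0}=0$ and $u_{j+1}=\Pi_j(u_j+F_j)$. Then for all $\lambda>0$,
\[
\sum_je^j\,|\{u_j>\lambda e^j\}|\le\frac2\lambda\sum_j\int F_j .
\]
\end{lemma}

\begin{proof}
Let $m_j=\int(u_j-\lambda e^j)_+$. Then
\[
m_{j+1}+\lambda(e^{j+1}-e^j)\,|\{u_{j+1}>\lambda e^{j+1}\}|
\le\int(u_{j+1}-\lambda e^j)_+\le m_j+\int F_j ,
\]
where the second inequality follows from Jensen's inequality. Sum over $j$, and use $m_{j_0}=0$ and $1-e^{-1}\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
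Let $N=\ker h$ and $N_R=N\cap B_R$, so that $N_R$ has Haar measure $|N_R|=cR^\nu$ in $N$. Put $g_s=\exp(sX_1)$. Each $x\in G$ is uniquely $ng_s$ with $n\in N$ and $s=h(x)$. Conjugation by $g_s$ is unipotent, so it preserves the Haar measure $dn$, and $dx=dn\,ds$.

Let $F=\chi f$. By monotone convergence, we may assume that $F$ is bounded and supported in a set
\[
\mathcal K=\{ng_s:n\in N_b,\ -b\le s<b\},
\]
where $b$ is a positive integer, and we need only estimate the part of the level set lying in $\mathcal K$. The constants below will not depend on $b$. For an integer $j$, define a function on $N_b$ by $F_j(n)=\int_j^{j+1}F(ng_s)\,ds$. Then $\sum_j\int F_j\,dn=\|f\|_1$.

We first construct a random family of intervals. Fix $l_0$ with $2^{l_0}\ge8b$, and choose $\sigma$ uniformly from $\{0,\dots,2^{l_0}-1\}$. By an \textbf{interval} we mean a set of integers
\[
I=\sigma+2^lp+\{0,\dots,2^l-1\},\qquad 0\le l\le l_0,\quad p\in\mathbb Z,
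\]
which meets $[-b,b)$. Its length is $|I|=2^l$. Two intervals are nested or disjoint. For integers $-b\le i<j<b$, let $I(i,j)$ be the smallest interval containing both, if there is one.

Next we attach to each interval a random partition of $N_b$. Let $\kappa$ be a large constant, to be chosen below independently of $a$ and $b$. Put
\[
R_I=\kappa a|I|^{1/2},\qquad V_I=g_{\min I}\,N_{R_I}\,g_{\min I}^{-1}.
\]
The set $V_I$ is symmetric and has measure $cR_I^\nu$. Take a box in $N$ containing $N_bV_I$ for each of the finitely many $I$ that can occur. Let $z_1,z_2,\dots$ be independent uniform points of this box, independent of $\sigma$. For $n\in N_b$, the \textbf{$I$-label} of $n$ is the first index $p$ such that $z_p\in nV_I$. Almost surely the $z_p$ are dense in the box, so all labels are defined. Considering the first point that falls in $nV_I\cup n'V_I$, we see that, given $\sigma$,
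\begin{equation}\label{labels}
\Prob\{n,n'\text{ have different $I$-labels}\}=\frac{|nV_I\,\triangle\,n'V_I|}{|nV_I\cup n'V_I|}.
\end{equation}
Let $\mathcal Q_I$ be the partition of $N_b$ in which two points share a cell if their $I'$-labels agree for every interval $I'\supset I$, including $I$ itself. Each cell lies in some $z_pV_I$, so it has measure at most $|V_I|$. Also, $\mathcal Q_I$ refines $\mathcal Q_{I'}$ when $I\subset I'$.

Let $\Pi_{ij}$ be the conditional expectation on $(N_b,dn)$ with respect to $\mathcal Q_{I(i,j)}$, or zero if $I(i,j)$ does not exist. Set
\[
u_j=\sum_{-b\le i<j}\Pi_{ij}F_i\qquad(-b\le j<b).
\]
The interval $I(i,j+1)$ exists exactly when $I(i,j)$ and $I(j,j+1)$ both do. In that case these two are nested, and $I(i,j+1)$ is the larger. Hence $\Pi_{j,j+1}\Pi_{ij}=\Pi_{i,j+1}$, and $u_{j+1}=\Pi_{j,j+1}(u_j+F_j)$. So Lemma \ref{telescope} gives, for almost every outcome and every $\lambda'>0$,
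\begin{equation}\label{model}
\sum_je^j\,|\{u_j>\lambda'e^j\}|\le2\|f\|_1/\lambda' .
\end{equation}

It remains to compare $F*\Lambda_a$ with $u_j$. Let $x=ng_s$ and $y=n'g_{s'}$ be points of $\mathcal K$ with $\Lambda_a(y^{-1}x)\ne0$. Put $j=\lfloor s\rfloor$, $i=\lfloor s'\rfloor$ and $\ell=j-i$. Since $s-s'\ge1$, we have $\ell\ge1$ and $\ell/2\le s-s'\le2\ell$. Call the pair $(x,y)$ \textbf{good} if $I(i,j)$ exists and has length less than $4\ell$, and $n,n'$ lie in the same cell of $\mathcal Q_{I(i,j)}$.

\begin{claim}\label{good}
If $\kappa$ is large enough, each such pair is good with probability at least $\frac14$.
\end{claim}

\begin{proof}[Proof of Claim \ref{good}]
Choose $l$ with $2\ell\le2^l<4\ell$, so that $l\le l_0$. The integers $i,j$ lie in a common interval of length $2^l$ with probability $1-\ell2^{-l}\ge\frac12$. Fix a value of $\sigma$ for which they do, and let $I$ be any interval containing both. Then $|I|>\ell$.

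Let $v=y^{-1}x\,g_{s'-s}\in N$. Both $y^{-1}x$ and $g_{s'-s}$ lie in $B_{a\sqrt{2\ell}}$. So by Lemma \ref{boxes}, $v\in N_r$ with $r=(1+C_0)a\sqrt{2\ell}$. For $\kappa\ge\sqrt2(1+C_0)$ we have $r\le R_I$. Now $n'^{-1}n=g_{s'}vg_{s'}^{-1}$, and therefore
\[
|nV_I\,\triangle\,n'V_I|=|(gvg^{-1})N_{R_I}\,\triangle\,N_{R_I}|,\qquad\text{where } g=g_{s'-\min I}.
\]
Since $\|g\|\le|I|^{1/2}\le R_I$, Lemma \ref{boxes} gives $(gvg^{-1})N_{R_I}\subset N_{R_I+C_0r}$. The probability in \eqref{labels} is thus at most
\[
\frac{2\,|N_{R_I+C_0r}\setminus N_{R_I}|}{|N_{R_I}|}\le\frac{Cr}{R_I}\le\frac C\kappa\Big(\frac\ell{|I|}\Big)^{1/2}.
\]
The intervals containing $i$ and $j$ have distinct dyadic lengths, all greater than $\ell$. So these probabilities sum to at most $C/\kappa$, which is at most $\frac12$ for large $\kappa$.
\end{proof}

Fix such a $\kappa$. For $x=ng_s\in\mathcal K$, consider the random variable
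\[
H(x)=\int_{\{y:\,(x,y)\text{ good}\}}F(y)\Lambda_a(y^{-1}x)\,dy .
\]
For a good pair, $\Lambda_a(y^{-1}x)\le(\ell/2)^{-\nu/2}\le Ca^\nu/|V_{I(i,j)}|$, and the common cell of $n$ and $n'$ has measure at most $|V_{I(i,j)}|$. Hence
\[
H(x)\le Ca^\nu u_j(n)\qquad\text{for almost every } n,\quad j=\lfloor s\rfloor .
\]
On the other hand, $0\le H(x)\le F*\Lambda_a(x)$, and $\Ex H(x)\ge\frac14F*\Lambda_a(x)$ by the claim. So $H(x)\ge\frac18F*\Lambda_a(x)$ with probability at least $\frac18$.

If $S_{\Lambda_a}f(x)>\lambda$, then $F*\Lambda_a(x)>\lambda e^j$, so $H(x)>\lambda e^j/8$ with probability at least $\frac18$. Fubini's theorem and \eqref{model} now give
\[
\mu\{x\in\mathcal K:S_{\Lambda_a}f(x)>\lambda\}
\le8\,\Ex\sum_je^{j+1}\,|\{u_j>ca^{-\nu}\lambda e^j\}|
\le\frac{Ca^\nu\|f\|_1}\lambda .\qedhere
\]
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm-main}]
Let $w=w(D)$ and $\beta\ge\max(0,\alpha-1-w/2)$. By Proposition \ref{local} it is enough to consider $T_\infty$. Write $K=K_0+K_\infty$, according as $t<1$ or $t>1$. By Lemma \ref{harnack}, $K_\infty$ is locally bounded and $T_\infty=S_{K_\infty}$. By \eqref{k0tail}, $K_0$ is integrable with respect to $dx$ outside any neighborhood of $e$.

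Apply Theorem \ref{kernel} with $M=Q+1$. It shows that $K$ is integrable on $\{h<1,\ \|x\|\ge R_0\}$. On $\{h\ge1,\ \|x\|\ge R_0\}$ it gives
\[
|K|\le Ch^\beta\Lambda,\qquad\text{where }\ \Lambda=\sum_{l\ge0}2^{-lM}\Lambda_{2^l},
\]
because $\alpha-(w+Q)/2\le\beta-\nu/2$. Altogether, $|K_\infty|\le k+Ch_*^\beta\Lambda$ for some $k\ge0$ with $\int k\,dx<\infty$.

By \eqref{young}, $S_k$ is bounded on $L^1(\mu)$. By Theorem \ref{cone}, for $f\ge0$,
\[
\mu\{S_\Lambda f>2\lambda\}\le\sum_{l\ge0}\mu\{2^{-lM}S_{\Lambda_{2^l}}f>2^{-l}\lambda\}
\le C\sum_{l\ge0}2^{l(\nu+1-M)}\frac{\|f\|_1}\lambda\le\frac{C\|f\|_1}\lambda .
\]
So $W=S_k+S_\Lambda$ is of weak type $(1,1)$. For $\tau\ge1$, put $k_\tau=h_*^\beta\Lambda1_{\{h>\tau\}}$. Then
\[
|T_\infty f|\le C\tau^\beta W|f|+CS_{k_\tau}|f| .
\]
The integrals of $\Lambda$ over the slices $\{h=s\}$ are bounded, so \eqref{young} gives $\|S_{k_\tau}\|_{2\to2}\le C\int_\tau^\infty s^\beta e^{-s/2}\,ds\le Ce^{-\tau/8}$. The result follows from Lemma \ref{splitting}.
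\end{proof}

\section{The optimal exponent $\beta$}\label{sec-optimal}

We now let $G$ be any connected Lie group again. We bound $\beta$ from below by comparing two estimates for $\|T\|_{p\to p}$ as $p\downarrow1$. The first is Marcinkiewicz's argument.

\begin{lemma}\label{marcinkiewicz}
If $T$ is of weak type $L\log^\beta L$, then $\|T\|_{p\to p}\le C(p-1)^{-1-\beta}$ for $1<p\le\frac32$.
\end{lemma}

\begin{proof}
Splitting $f\in L^p\cap L^2$ at height $\lambda$, we get
\[
\mu\{|Tf|>2\lambda\}\le C\int_{|f|>\lambda}\frac{|f|}\lambda\log^\beta\Big(e+\frac{|f|}\lambda\Big)d\mu
+C\int_{|f|\le\lambda}\frac{|f|^2}{\lambda^2}\,d\mu .
\]
Multiply by $\lambda^{p-1}$, integrate, and substitute $\lambda=s|f|$. This gives
\[
\|Tf\|_p^p\le C\|f\|_p^p\Big(\int_0^1s^{p-2}\log^\beta(e+1/s)\,ds+\int_1^\infty s^{p-3}\,ds\Big)
\le C(p-1)^{-1-\beta}\|f\|_p^p .\qedhere
\]
\end{proof}

\begin{lemma}\label{test}
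Let $w=w(D)$. Suppose that $w=0$, or that $G$ is nilpotent and simply connected. Then for each $\tau\ge1$ there is a function $\Phi$ such that
\[
\|\Phi\|_\infty\le C\tau^{w/2},\qquad \Re\int\Phi\,Dp_t\,d\mu\ge\tfrac12\quad\text{for }\tau\le t\le2\tau .
\]
\end{lemma}

\begin{proof}
The integral equals $\int\Phi\,D^\sharp q_t\,dx$, where $q_t=\chi p_t$ as before. By \eqref{volume} and \eqref{gauss}, each $X_Jq_t$ is integrable. Since $dx$ is right-invariant, $\int X_Jq_t\,dx=0$ for every nonempty word. So $\int D^\sharp q_t\,dx$ is the constant term of $D^\sharp$. If $w=0$, this is nonzero, and we take $\Phi$ to be its reciprocal.

In the nilpotent case, let $A$ be the formal transpose of $D^\sharp$ with respect to $dx$. Up to sign, transposition reverses words, so $A\in\U_w\setminus\U_{w+1}$. Take $P$ as in Lemma \ref{pbw}. Let $\varphi$ be a smooth function supported in $B_2$ and equal to $1$ near $B_1$, and set
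\[
\Phi=P\cdot(\varphi\circ\delta_R^{-1}),\qquad R=\kappa\sqrt\tau,\quad\kappa\ge1 .
\]
Then $|\partial^\gamma\Phi|\le C_\gamma R^{w-[\gamma]}$. By \eqref{diffop}, $|A\Phi|\le C_1$ with $C_1$ independent of $R$. Also $A\Phi=1$ on $B_R$. Hence
\[
\Re\int\Phi\,D^\sharp q_t\,dx=\Re\Ex\big[A\Phi(\xi_t)\big]\ge1-(1+C_1)\,\Prob\{\|\xi_t\|>R\}.
\]
By Lemma \ref{moments}, this is at least $\frac12$ for all $t\le2\tau$ if $\kappa$ is a sufficiently large constant.
\end{proof}

\begin{proposition}\label{lower}
Under the hypotheses of Lemma \ref{test}, $\|T\|_{p\to p}\ge c(p-1)^{w/2-\alpha}$ for all $p>1$ sufficiently close to $1$.
\end{proposition}

\begin{proof}
Let $\tau=1/(p-1)\ge2$. Fix $\psi\in C_c^\infty(1,2)$ with $\psi\ge0$ and $\int\psi=1$, and set
\[
u=\frac1\tau\int_0^\infty\psi(t/\tau)\,p_t\,dt,\qquad f=L^\alpha u ,
\]
so that $Tf=Du$.

To estimate $f$, take an integer $l>\alpha$. The spectral theorem and integration by parts give
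\[
f=\frac1{\Gamma(l-\alpha)}\int_0^\infty s^{l-\alpha-1}L^le^{-sL}u\,ds,\qquad
L^le^{-sL}u=\tau^{-1-l}\int_0^\infty\psi^{(l)}(t/\tau)\,p_{t+s}\,dt .
\]
These integrals converge absolutely in $L^2(\mu)$, since $L\ge\frac14$. Therefore
\[
f=\tau^{-1-\alpha}\int_\tau^\infty\psi_\alpha(t/\tau)\,p_t\,dt,\qquad
\psi_\alpha(t)=\frac1{\Gamma(l-\alpha)}\int_0^\infty s^{l-\alpha-1}\psi^{(l)}(t-s)\,ds .
\]
The function $\psi_\alpha$ is continuous, and integrating by parts $l$ times shows that it is $O(t^{-\alpha-1})$ at infinity. So it is integrable. For $t\ge1$ we have $\|p_t\|_p\le\max(\|p_t\|_1,\|p_t\|_2)\le C$. It follows that
\begin{equation}\label{fnorm}
\|f\|_p\le C\tau^{-\alpha}.
\end{equation}

On the other hand, Lemma \ref{test} gives $\|Du\|_1\ge c\tau^{-w/2}$. By \eqref{volume} and \eqref{gauss}, there is a constant $C_2$ such that
\[
\int_{|x|\ge C_2\tau}|Dp_t|\,d\mu\le Ce^{-\tau}\qquad(\tau\le t\le2\tau).
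\]
So for large $\tau$, H\"older's inequality gives
\[
\tfrac c2\,\tau^{-w/2}\le\int_{B(e,C_2\tau)}|Du|\,d\mu\le\mu(B(e,C_2\tau))^{1-1/p}\,\|Du\|_p\le C\|Tf\|_p ,
\]
where we used \eqref{volume} and $1-1/p\le1/\tau$. Comparing with \eqref{fnorm} completes the proof.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm-general} and \ref{thm-main}]
Suppose that $w(D)=0$, or that $G$ is nilpotent and simply connected. If $T$ is of weak type $L\log^\beta L$, then Lemma \ref{marcinkiewicz} and Proposition \ref{lower} force $1+\beta\ge\alpha-w(D)/2$.
\end{proof}

\section{Consequences}\label{sec-conseq}

Combining the two main theorems with Lemma \ref{marcinkiewicz} and Proposition \ref{lower}, we also obtain the growth of the $L^p$ norms.

\begin{corollary}
Suppose that $w(D)=0$, or that $G$ is nilpotent and simply connected. If $w(D)\le2\alpha-2$, then
\[
\|T\|_{p\to p}\asymp(p-1)^{w(D)/2-\alpha}\qquad\text{as } p\downarrow1 .
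\]
\end{corollary}

For a single word on a stratified group, the Euclidean rule of Example \ref{ex-Rm} survives.

\begin{corollary}\label{words}
Let $G$ be stratified, with $X_1,\dots,X_m$ a basis of the first layer. Let $X_J$ be a word of length $k\ge1$ in which $X_1$ occurs $q$ times, and let $\beta\ge0$. Then $X_JL^{-k/2}$ is of weak type $L\log^\beta L$ if and only if $\beta\ge q/2-1$.
\end{corollary}

\begin{proof}
Let $X_{J'}$ be the word obtained by deleting each $X_1$. Then $X_J^\sharp\equiv(-1)^qX_{J'}$ modulo $\U_{k-q+1}$. The first-layer coordinates dual to $X_2,\dots,X_m$ have degree $1$. Applying $X_{J'}$ to the product of the coordinates corresponding to its letters gives a nonzero constant. So $X_{J'}\notin\U_{k-q+1}$ by \eqref{diffop}, and $w(X_J)=k-q$.
\end{proof}

Linear combinations can behave better than their terms. To see this explicitly, let $G$ be an H-type group \cite{Ka}. That is, $\g=\mathfrak v\oplus\mathfrak z$ is a step two algebra with an inner product, $\mathfrak z$ is its center, and the maps $J_Z:\mathfrak v\to\mathfrak v$ defined by $\langle J_ZX,X'\rangle=\langle Z,[X,X']\rangle$ satisfy $J_Z^2=-|Z|^2I$. Let $X_1,\dots,X_m$ be an orthonormal basis of $\mathfrak v$, and $Z_1,Z_2,\dots$ a basis of $\mathfrak z$. Every combination of words of length $k$ can be written uniquely as
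\begin{equation}\label{htype}
D=\sum_{|\gamma|+2|\zeta|+q=k}c_{\gamma\zeta q}\,X_2^{\gamma_2}\cdots X_m^{\gamma_m}\,Z^\zeta X_1^q ,
\end{equation}
where $\gamma$ and $\zeta$ are multi-indices.

\begin{corollary}\label{cor-htype}
On an H-type group, let $D\ne0$ be given by \eqref{htype} with $k\ge1$, and let $q^*$ be the largest value of $q-|\zeta|$ among the nonzero terms. For $\beta\ge0$, the transform $DL^{-k/2}$ is of weak type $L\log^\beta L$ if and only if $\beta\ge q^*/2-1$. In particular, it is of weak type $(1,1)$ if and only if $q^*\le2$.
\end{corollary}

\begin{proof}
For $Z\in\mathfrak z$ we have $Z=[X_1,J_ZX_1]$, with $J_ZX_1$ orthogonal to $X_1$. Hence $\g_3=\mathfrak z$ and $\g_4=0$. So the basis $X_2,\dots,X_m,Z_1,Z_2,\dots,X_1$ satisfies \eqref{adapted}, with each $Z_i$ of weight $3$. To form $D^\sharp$, replace $X_1^q$ by $(X_1-1)^q$ in \eqref{htype}. There is no cancellation between different terms, because $\gamma$ and $\zeta$ determine $q$. By Lemma \ref{pbw}, $w(D)$ is the least value of $|\gamma|+3|\zeta|$ among the nonzero terms, which is $k-q^*$.
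\end{proof}

Corollaries \ref{words} and \ref{cor-htype} prove the assertions of Example \ref{ex-heis}. The extra decay of $Z$ comes from its being a bracket with the drift. For comparison, take $\R\times\mathbb H_1$ with the drift $X_1$ along the factor $\R$. Then $Z$ has weight $2$, and $ZX_1^3L^{-5/2}$ has the exact exponent $\beta=\frac12$.

\end{document}
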